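\documentclass[12pt,leqno]{amsart}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pt}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

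\title[Codimension-Free Michael-Simon-Sobolev Inequalities]
{Michael-Simon-Sobolev Inequalities with Constants Independent of the Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21, 49Q20; Secondary 53A07, 94A17}
\keywords{Michael-Simon inequality, intermediate Ricci curvature, Gaussian channel, area-minimizing current}

\begin{abstract}
We improve the constant in the Michael-Simon-Sobolev inequality in high codimension.
For all $n$-dimensional submanifolds of a Euclidean space of any dimension, we obtain a constant that is at least $(5/8)^{1/n}$ times the sharp constant of $\R^n$.
For area-minimizing submanifolds of manifolds with nonnegative intermediate Ricci curvature, we obtain the sharp constant in every codimension.
\end{abstract}

\maketitle

\section{Introduction}

This article has two parts, both about the constant in the Michael-Simon-Sobolev inequality when the codimension is large.
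The first part treats arbitrary submanifolds of Euclidean space and determines the best constant up to a factor $(8/5)^{1/n}$.
The second part treats area-minimizing submanifolds of manifolds with nonnegative intermediate Ricci curvature and determines it exactly.
The first relies on estimation theory for the Gaussian channel, and the second adapts the strategy of F. Almgren's \cite{Alm86}.

Throughout, $n\geq 2$ and $M$ is a complete connected noncompact Riemannian manifold of dimension $N=n+m$ with asymptotic volume ratio
\[
\theta=\lim_{r\to\infty}\frac{|B_r(o)|}{|B^N|r^N},
\]
where $B^k$ is the unit ball of $\R^k$.
For a compact $n$-dimensional submanifold $\Sigma\subset M$, possibly with boundary, with mean curvature vector $H$, we put
\[
\cP(f):=\int_\Sigma|\nabla^\Sigma f|+\int_{\pt\Sigma}f+\int_\Sigma f|H|.
\]
We ask for which $\kappa$ the inequality
\begin{equation}\label{MS}
n\big(\kappa\,\theta\,|B^n|\big)^{\frac1n}\left(\int_\Sigma f^{\frac n{n-1}}\right)^{\frac{n-1}n}\leq \cP(f)
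\end{equation}
holds for all positive smooth $f$.
Flat balls show that one cannot expect more than $\kappa=1$.
Theorem 1.3 of K.-H. Wang's \cite{Wan} states that if $\Ric_n,\Ric_m\geq0$ and $m\geq2$, then \eqref{MS} holds with
\[
\kappa=\beta_{n,m}:=\frac{(n+m)|B^{n+m}|}{m|B^m||B^n|}=\frac{\Gamma(\frac m2)\Gamma(\frac n2+1)}{\Gamma(\frac{n+m}2)}.
\]
This constant is due to S. Brendle \cite{Bre21,Bre23}, who assumed nonnegative sectional curvature.
The curvature hypothesis was also weakened by H. Ma and J. Wu \cite{MW}, and K.-K. Kwong, J. Lee, and F. Ricci \cite{KLR} reduced it to $\Ric_n\geq0$ alone (see Definition \ref{def_Ric} for the convention).
The constant is the same in all these works.
It equals $1$ for $m=2$, but for $m\geq3$ it tends to $0$ as either $m$ or $n$ grows.

\subsection{Submanifolds of Euclidean Space}
Define
\[
\kappa_2:=\frac{e^3}{10}\Big(\frac9{10}\Big)^9=0.778\ldots,\qquad
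\kappa_n:=\frac{(2\pi)^{\frac n2}\,e^{\frac{n-1}2}}{(n+1)^{\frac{n+1}2}\,|B^n|}\quad(n\geq3).
\]
For $n\geq 3$ these numbers increase from $\kappa_3=0.638\ldots$ to $\sqrt\pi/e=0.652\ldots$ (Remark \ref{rmk_kappa}).
In particular $\kappa_n>5/8$ for every $n$.

\begin{theorem}\label{thm_Euc}
Let $m\geq1$ be arbitrary, and let $\Sigma\subset\R^{n+m}$ be a compact submanifold of dimension $n$, possibly with boundary.
Then every positive smooth function $f$ on $\Sigma$ satisfies
\[
n\big(\kappa_n|B^n|\big)^{\frac1n}\left(\int_\Sigma f^{\frac n{n-1}}\right)^{\frac{n-1}n}\leq\int_\Sigma|\nabla^\Sigma f|+\int_{\pt\Sigma}f+\int_\Sigma f|H|.
\]
\end{theorem}

Taking $f=1$ gives the isoperimetric inequality for minimal submanifolds up to a universal factor in the volume:

\begin{corollary}\label{cor_min}
A compact minimal submanifold $\Sigma^n$ of any Euclidean space satisfies
\[
|\pt\Sigma|^n\geq\tfrac58\,n^n|B^n|\,|\Sigma|^{n-1}.
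\]
If $n=2$, then $|\pt\Sigma|^2\geq3.11\,\pi|\Sigma|$.
\end{corollary}

We have $\kappa_n>\beta_{n,m}$ for all $n\geq2$ and $m\geq3$, because $\beta_{2,m}=2/m$ and $\beta_{n,m}\leq\beta_{3,3}=3\pi/16$ for $n\geq3$.
Other earlier results in high codimension are the following.
\begin{itemize}
\item The original inequality is due to W. Allard \cite{All72} and to J. Michael and L. Simon \cite{MS73}.
The constant in \cite{MS73} does not depend on $m$, but it corresponds to $\kappa=(4^{n+1}n)^{-n}$.
See also P. Castillon's \cite{Cas10}, and \cite{Sun} for a refinement of Brendle's constant.

\item B.-X. Han and Z.-F. Xu \cite{HX} recently reached $\kappa=1$ in $\R^{n+m}$ for $m\leq4$.
The new range of Theorem \ref{thm_Euc} is therefore $m\geq5$.

\item For minimal surfaces, A. Stone \cite{Sto03} proved $|\pt\Sigma|^2\geq2\sqrt2\,\pi|\Sigma|$ in every codimension.

\item For $L^p$ inequalities with $p\geq2$, the sharp constant is known in every codimension.
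J. Case and D. Mengesha \cite{CM} treated $p=2$, and Z.-F. Xu and Z.-N. Zhu \cite{XZ} treated minimal submanifolds for $2\leq p<n$, improving on \cite{BKM}.
Neither work covers $p=1$.
\end{itemize}
We know of no earlier bound for $p=1$ in which $\kappa$ stays away from $0$ uniformly in $n$ and $m$.

The proof uses neither optimal transport nor the ABP method.
We choose a random point of $\Sigma$, add Gaussian noise of variance $t$, and try to recover the point.
The first variation formula bounds the estimation error from below at every $t$, and these errors integrate to a quantity that is controlled by $\log|\Sigma|$.
For smooth densities on $\R^n$, this is the classical route from the Bayesian Cram\'er-Rao bound \cite{GL95} and de Bruijn's identity to the entropy inequality of A. Stam \cite{Sta59}.
That route requires an $L^2$ bound on the first variation, and here only an $L^1$ bound is available.
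The new step is to draw the point from a measure that is extremal for the Cheeger constant of $\Sigma$.
For such a measure the $L^1$ bound acts as an $L^\infty$ bound, up to an error that involves only one of the $n$ tangent directions (Lemmas \ref{lem_measure} and \ref{lem_alg}).

\subsection{Area-Minimizing Submanifolds under Nonnegative Intermediate Ricci Curvature}
We call a compactly supported integral current \emph{area-minimizing} if it has least mass $\M$ among compactly supported integral currents with the same boundary.

\begin{theorem}\label{thm_fill}
Suppose $\Ric_n\geq0$ on $M^{n+m}$, with $m\geq1$ arbitrary.
Then every area-minimizing integral $n$-current $T$ in $M$ satisfies
\[
n\big(\theta|B^n|\big)^{\frac1n}\,\M(T)^{\frac{n-1}n}\leq\M(\pt T).
\]
\end{theorem}

\begin{corollary}\label{cor_sharp}
Suppose $\Ric_n\geq0$, and let $\Sigma^n\subset M$ be a compact oriented area-minimizing submanifold of any codimension.
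Then \eqref{MS} holds with $\kappa=1$.
\end{corollary}

The constant is optimal for every $n$, $m$, and $\theta\in(0,1]$ (Remark \ref{rmk_sharp}).
For $M=\R^{n+m}$, Theorem \ref{thm_fill} is Almgren's theorem \cite{Alm86}.
For curved $M$, the results of \cite{Bre23,Wan,MW,KLR} give $\kappa=1$ only when $m\leq2$.

As in \cite{Alm86}, we pass to an extremal cycle, which has bounded mean curvature, and apply a Willmore-type inequality to it.
We find the cycle by Ekeland's principle, a device used for filling inequalities by L. Ambrosio and B. Kirchheim \cite{AK00}.
For smooth submanifolds the Willmore inequality that we need goes back to \cite{HK78,AFM20}; under our curvature hypothesis it is due to Pan and Yi, see \cite{KLR}.
We extend it to varifolds.
Euclidean versions of this extension appear in \cite{Alm86} and in M. Santilli's \cite{San20}.

\subsection{What Remains Open}
The statement one would most like is \eqref{MS} with $\kappa=1$ for every $\Sigma$ and every $m$, assuming only $\Ric_n\geq0$.
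We neither prove nor disprove it.
In Euclidean space we leave a factor of less than $8/5$ in $\kappa$.
In curved ambient spaces we improve $\beta_{n,m}$ only for area-minimizing $\Sigma$.
Also, \cite{Bre23,KLR} have $\sqrt{|\nabla^\Sigma f|^2+f^2|H|^2}$ in place of $|\nabla^\Sigma f|+f|H|$, whereas we keep the form used in \cite{Wan}.
The two forms agree when $f$ is constant or $H=0$.

\subsection{Outline}
Section \ref{sec_prelim} collects the tools that we quote.
Section \ref{sec_est} bounds the estimation error and the mutual information of measures on submanifolds.
Section \ref{sec_proofs} proves the two theorems.
The appendix contains a lemma on nearest points to varifolds.

\section{Preliminaries}\label{sec_prelim}

For a linear map $C$, we write $|C|$ for its Hilbert-Schmidt norm.
If $P$ is a plane with orthonormal basis $e_i$, then $\tr_PC=\sum_i\langle Ce_i,e_i\rangle$.
We start with the usual reduction to domains.

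\begin{lemma}\label{lem_coarea}
Suppose $c|E|^{\frac{n-1}n}\leq|\pt E|+\int_E|H|$ for every compact $n$-dimensional submanifold $E\subset\Sigma\setminus\pt\Sigma$ with smooth, possibly empty, boundary.
Then $c\|f\|_{L^{n/(n-1)}}\leq\cP(f)$ for every smooth $f\geq0$.
\end{lemma}

\begin{proof}
Multiply $f$ by cut-offs $\lambda_j\uparrow1$ with $\int_\Sigma f|\nabla^\Sigma\lambda_j|\to\int_{\pt\Sigma}f$.
This reduces the claim to the case where $f$ vanishes near $\pt\Sigma$.
By Sard's theorem the hypothesis applies to $E_s=\{f\geq s\}$ for a.e.\@ $s>0$.
Minkowski's inequality gives $\|f\|_{L^{n/(n-1)}}\leq\int_0^\infty|E_s|^{\frac{n-1}n}ds$, and the coarea formula gives $\cP(f)=\int_0^\infty(|\pt E_s|+\int_{E_s}|H|)\,ds$.
\end{proof}

Next we recall the Gaussian channel.
Let $X$ be a bounded random vector in $\R^N$ with law $\mu$, and let $G$ be an independent standard Gaussian vector.
Let $\gamma_t$ be the density of $\sqrt t\,G$.

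\begin{definition}
For $t>0$ put $\hat x_t(y)=\E[X\mid X+\sqrt t\,G=y]$.
The \emph{normalized estimation error} and the \emph{mutual information} are
\begin{align*}
\cE(t)&=\frac1t\,\E\big|X-\hat x_t(X+\sqrt t\,G)\big|^2,\\
I(t)&=\iint\gamma_t(y-x)\log\frac{\gamma_t(y-x)}{(\mu*\gamma_t)(y)}\,dy\,d\mu(x).
\end{align*}
\end{definition}

Since relative entropy is nonnegative, replacing $\mu*\gamma_t$ by another probability density can only increase the last integral.
The two quantities are linked by the I-MMSE formula, a form of de Bruijn's identity:

\begin{theorem}[Guo-Shamai-Verd\'u \cite{GSV05}]\label{thm_IMMSE}
$\displaystyle I(t)=\frac12\int_t^\infty\cE(s)\,\frac{ds}s$.
\end{theorem}

The map $\hat x_t$ is bounded, so $w_t(x):=\E\,\hat x_t(x+\sqrt t\,G)$ is smooth.
Define
\begin{equation}\label{def_bC}
b=\frac{x-w_t(x)}{\sqrt t},\qquad C=Dw_t,\qquad\text{so that}\qquad\sqrt t\,Db=\Id-C.
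\end{equation}

\begin{lemma}[Cram\'er-Rao bound]\label{lem_CR}
$\cE(t)\geq\int(|b|^2+|C|^2)\,d\mu$.
\end{lemma}

\begin{proof}
Fix $x$ and let $Z=(\hat x_t(x+\sqrt t\,G)-x)/\sqrt t$.
Then $\E Z=-b(x)$, and differentiating the Gaussian kernel gives $\E[ZG_j]=\pt_jw_t(x)$.
Bessel's inequality for the orthonormal system $1,G_1,\dots,G_N$ gives $\E|Z|^2\geq|b(x)|^2+|C(x)|^2$.
Now integrate in $x$.
\end{proof}

We turn to the tools for the second part, where $c(x,y)=\frac12d_M(x,y)^2$.

\begin{definition}\label{def_Ric}
As in \cite{Wan}, $\Ric_n\geq0$ means that $\sum_{i=1}^nR(w,e_i,w,e_i)\geq0$ for every tangent vector $w$ and all orthonormal $e_1,\dots,e_n$ at the same point.
In \cite{MW,KLR} the same condition is written $\Ric_{n-1}\geq0$.
\end{definition}

\begin{lemma}\label{lem_comp}
Suppose $\Ric_n\geq0$.
Let $s\mapsto\exp_x(sv)$, $s\in[0,1]$, be minimizing, with endpoint $y\neq x$ outside the cut locus of $x$.
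Then $|\det D(\exp_x)_v|\leq1$, and $\tr_P\Hess_xc(\cdot,y)\leq n-1$ for every $(n-1)$-plane $P\perp v$.
\end{lemma}

\begin{proof}
Taking $e_n$ parallel to $w$ in Definition \ref{def_Ric} shows that $\sum_{i<n}R(w,e_i,w,e_i)\geq0$ for orthonormal $e_1,\dots,e_{n-1}\perp w$.
Averaging gives $\Ric\geq0$, so the first claim is Bishop's inequality.
The second follows from the index lemma with the fields $(1-s)E_i(s)$, where the $E_i$ are the parallel transports of an orthonormal basis of $P$.
\end{proof}

We use the standard compactness, slicing, and boundary rectifiability theorems for currents \cite{Fed69,Sim83}, together with the following two results.

\begin{theorem}[Ekeland \cite{Eke74}]\label{thm_Eke}
Let $(\cR,d)$ be a complete metric space and $F:\cR\to[0,\infty]$ lower semicontinuous, with $F(T)<\infty$.
Then there is $R\in\cR$ such that $F(R)+d(R,T)\leq F(T)$ and $F(R)\leq F(R')+d(R,R')$ for all $R'\in\cR$.
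\end{theorem}

\begin{theorem}[Menne \cite{Men13}]\label{thm_Menne}
Let $V$ be an integral $k$-varifold with locally bounded first variation.
Then $\|V\|$-almost all points are covered by countably many $k$-dimensional $C^2$ submanifolds $L_j$.
On each $L_j$, the mean curvature vectors of $V$ and of $L_j$ agree $\|V\|$-a.e.
\end{theorem}

\begin{remark}
Theorem \ref{thm_Menne} is stated in \cite{Men13} for open subsets of Euclidean space.
It holds in $M$ as well: embed $M$ locally isometrically, and move the $L_j$ into $M$ by the nearest point projection.
At density points of $L_j\cap M$ this does not change $L_j$ to second order.
\end{remark}

\section{Estimation for Measures on Submanifolds}\label{sec_est}

In this section $\Sigma\subset\R^N$ is a compact submanifold of dimension $n$, possibly with boundary.
Its Cheeger constant is
\[
h:=\inf\Big\{\cP(g):g\geq0\text{ Lipschitz on }\Sigma,\ \int_\Sigma g=1\Big\}.
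\]
The first lemma provides the measure that we send through the channel.

\begin{lemma}[Extremal measure]\label{lem_measure}
There is a Borel probability measure $\mu$ on $\Sigma$ such that
\begin{equation}\label{extremal}
\int\dv_\Sigma Y\,d\mu\leq h\int\psi\,d\mu+\int|\nabla^\Sigma\psi|\,d\mu
\end{equation}
for every $C^1$ vector field $Y$ and every $C^1$ function $\psi$ on $\R^N$ with $|Y|\leq\psi$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $g\geq0$ be Lipschitz with $\int_\Sigma g=1$.
Let $\sigma_g$ be the sum of the measures $(|\nabla^\Sigma g|+g|H|)\,\cH^n$ on $\Sigma$ and $g\,\cH^{n-1}$ on $\pt\Sigma$, so that its total mass is $\cP(g)$.
With $\nu$ the outer conormal, the divergence theorem gives
\[
\int_\Sigma g\dv_\Sigma Y=-\int_\Sigma\langle\nabla^\Sigma g+gH,Y\rangle+\int_{\pt\Sigma}g\langle Y,\nu\rangle\leq\int\psi\,d\sigma_g.
\]
Put $K=\max_\Sigma\psi$.
The definition of $h$, applied to $g(K-\psi)\geq0$, gives
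\[
h\int_\Sigma g(K-\psi)\leq\cP\big(g(K-\psi)\big)\leq\int(K-\psi)\,d\sigma_g+\int_\Sigma g|\nabla^\Sigma\psi|.
\]
Combining the two inequalities,
\[
\int_\Sigma g\dv_\Sigma Y\leq K\big(\cP(g)-h\big)+h\int_\Sigma g\psi+\int_\Sigma g|\nabla^\Sigma\psi|.
\]
Choose $g_j$ with $\cP(g_j)\to h$, and let $\mu$ be a weak limit of a subsequence of the measures $g_j\cH^n$.
The functions $\dv_\Sigma Y$, $\psi$, and $|\nabla^\Sigma\psi|$ are continuous on $\Sigma$, so \eqref{extremal} follows.
\end{proof}

Taking $Y(x)=x$ and $\psi$ constant shows that $h>0$.
From now on $\cE$, $I$, $b$, and $C$ refer to this measure $\mu$, and we write $a=h\sqrt t$.
Lemma \ref{lem_CR} and $2\sqrt t$ times \eqref{extremal} add up to
\begin{equation}\label{master}
\cE(t)\geq\int\Big(|b|^2+|C|^2+2\sqrt t\,\big(\dv_\Sigma Y-|\nabla^\Sigma\psi|\big)-2a\psi\Big)\,d\mu.
\end{equation}
We will take $Y$ and $\psi$ to be functions of $b$.
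The next lemma then removes the unknown matrix $C$ from the integrand.
It is the reason why the codimension plays no role.

\begin{lemma}\label{lem_alg}
Let $C$ be a linear map of $\R^N$, $P$ an $n$-plane, $e\in P$ a unit vector, $w\in\R^N$, and $\chi\in[0,1]$.
Then
\[
|C|^2+2\chi\tr_P(\Id-C)-2\langle w,e-Ce\rangle\geq n-(n-1)(1-\chi)^2-(1-\chi+|w|)^2.
\]
\end{lemma}

\begin{proof}
Complete $e_1=e$ to an orthonormal basis $e_1,\dots,e_n$ of $P$, so that $|C|^2\geq\sum_i|Ce_i|^2$.
For any vector $z$, the inequality $|Ce_i-z|^2\geq0$ can be written as
\[
|Ce_i|^2+2\langle z,e_i-Ce_i\rangle\geq1-|e_i-z|^2.
\]
Take $z=\chi e-w$ for $i=1$ and $z=\chi e_i$ for $i\geq2$, and sum over $i$.
\end{proof}

\begin{proposition}[Estimation error]\label{prop_error}
For $0<\epsilon<n$ put
\[
\chi=\min\Big\{1,\frac{n-\epsilon}{n-1}\Big\},\qquad a_n(\epsilon)=\frac{\epsilon}{\sqrt{(1+\epsilon)\chi}}.
\]
If $h\sqrt t=a_n(\epsilon)$, then $\cE(t)\geq n-\epsilon$.
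\end{proposition}

\begin{proof}
Let $\rho=\sqrt{(1+\epsilon)\chi}$, so that $a\rho=\epsilon$, and let $v=b/\rho$.
We use
\[
Y=\chi b,\qquad\psi=\frac{\chi\rho}2\big(1+|v|^2\big)\geq|Y|.
\]
At $x\in\Sigma$, choose a unit vector $e\in T_x\Sigma$ with $\pt_e\psi=|\nabla^\Sigma\psi|$.
By \eqref{def_bC},
\[
\sqrt t\,\big(\dv_\Sigma Y-|\nabla^\Sigma\psi|\big)=\chi\tr_{T_x\Sigma}(\Id-C)-\langle\chi v,e-Ce\rangle.
\]
Apply Lemma \ref{lem_alg} with $w=\chi v$, and note that $(1-\chi+\chi|v|)^2\leq1-\chi+\chi|v|^2$ by convexity.
The integrand of \eqref{master} is therefore at least
\[
\rho^2|v|^2+n-(n-1)(1-\chi)^2-\big(1-\chi+\chi|v|^2\big)-\chi\epsilon\big(1+|v|^2\big).
\]
The terms in $|v|^2$ cancel by the choice of $\rho$.
What is left is
\[
\chi\big(2n-1-\epsilon-(n-1)\chi\big),
\]
and this equals $n-\epsilon$ both for $\chi=1$ and for $\chi=\frac{n-\epsilon}{n-1}$.
\end{proof}

For surfaces, a bounded vector field gives a better constant.

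\begin{proposition}[Estimation error for surfaces]\label{prop_error2}
Let $n=2$, and for $0<\epsilon<2$ put
\[
\tilde a_2(\epsilon)=\frac{8\sqrt2\,\epsilon}{(2+\epsilon)\sqrt{(2-\epsilon)(20-\epsilon)}}.
\]
If $h\sqrt t=\tilde a_2(\epsilon)$, then $\cE(t)\geq2-\epsilon$.
\end{proposition}

\begin{proof}
Set
\[
\delta=\frac{\epsilon^2}4,\qquad\alpha=1-\delta,\qquad r=\sqrt{\frac{20-\epsilon}{2(2-\epsilon)}},\qquad\rho=\frac{\alpha r}2.
\]
Then $a\rho=\epsilon$ and $r^2-5=\frac{9\epsilon}{2(2-\epsilon)}$.
Also $\alpha r^2=\frac18(2+\epsilon)(20-\epsilon)\geq5$, so $\rho^2\geq\alpha$.
Define the $C^1$ function
\[
\chi(u)=\alpha\Big(1-\frac u{2\rho}\Big)\ \text{ for }0\leq u\leq\rho,\qquad\chi(u)=\frac{\alpha\rho}{2u}\ \text{ for }u\geq\rho.
\]
We use the $C^1$ field $Y=\chi(|b|)\,b$ and the constant $\psi=\alpha\rho/2\geq|Y|$.
Write $u=|b|$, and write the tangential part of $b$ as $|b^T|e$ with $e$ a unit tangent vector.
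By \eqref{def_bC},
\[
\sqrt t\,\dv_\Sigma Y=\chi\tr_{T_x\Sigma}(\Id-C)-\langle w,e-Ce\rangle,\qquad w=-\chi'(u)\,|b^T|\,\frac bu,
\]
with $w=0$ when $b=0$.
Since $|w|\leq u|\chi'(u)|$, Lemma \ref{lem_alg} shows that the integrand of \eqref{master} is at least $2-\alpha\epsilon-J(u)$, where
\[
J(u)=(1-\chi)^2+\big(1-\chi+u|\chi'|\big)^2-u^2.
\]
It remains to show that $J\leq\delta\epsilon$.
For $u\leq\rho$, put $s=\alpha u/\rho=2u/r$.
Then
\[
J=\Big(\delta+\frac s2\Big)^2+(\delta+s)^2-\frac{r^2s^2}4
=2\delta^2+3\delta s-\frac{r^2-5}4s^2
\leq2\delta^2+\frac{9\delta^2}{r^2-5}=\delta\epsilon.
\]
For $u\geq\rho$ we have $J=(1-\chi)^2+1-u^2$ and $\chi\leq\alpha/2$.
Hence $J'=2\chi(1-\chi)/u-2u\leq\alpha/u-2u<0$, and $J(u)\leq J(\rho)$.
\end{proof}

We also need an upper bound for the mutual information.
It holds for every probability measure on $\Sigma$.

\begin{lemma}\label{lem_info}
$\displaystyle\limsup_{t\to0}\Big(I(t)+\frac n2\log(2\pi et)\Big)\leq\log|\Sigma|$.
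\end{lemma}

\begin{proof}
Let $\Sigma'$ be a compact $n$-dimensional submanifold containing $\Sigma$ in its interior.
In the definition of $I$, replace $\mu*\gamma_t$ by the density $|\Sigma'|^{-1}\int_{\Sigma'}\gamma_t(y-x')\,dx'$.
Substituting $y=x+\sqrt t\,z$ and $x'=x+\sqrt t\,\xi$ gives
\[
I(t)+\frac n2\log t\leq\log|\Sigma'|-\int\E\log K_t(x,G)\,d\mu(x),
\]
where
\[
K_t(x,z)=\int_{(\Sigma'-x)/\sqrt t}e^{\langle z,\xi\rangle-|\xi|^2/2}\,d\cH^n(\xi).
\]
As $t\to0$, the rescaled submanifolds converge to $T_x\Sigma$, so
\[
\liminf_{t\to0}K_t(x,z)\geq(2\pi)^{\frac n2}e^{|z^T|^2/2}.
\]
Integrating only over $|\xi|\leq1$ gives $K_t(x,z)\geq c_0e^{-|z|}$, with $c_0>0$ independent of $x\in\Sigma$ and of small $t$.
Fatou's lemma therefore applies, and $\E|G^T|^2=n$ yields
\[
\liminf_{t\to0}\int\E\log K_t(x,G)\,d\mu(x)\geq\frac n2\log(2\pi e).
\]
Finally let $|\Sigma'|$ decrease to $|\Sigma|$.
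\end{proof}

\section{Proofs of the Michael-Simon-Sobolev Inequalities}\label{sec_proofs}

\subsection{Submanifolds of Euclidean space}

\begin{proof}[Proof of Theorem \ref{thm_Euc}]
Write $a(\epsilon)$ for $a_n(\epsilon)$ if $n\geq3$ and for $\tilde a_2(\epsilon)$ if $n=2$.
In both cases $a$ is a piecewise smooth increasing bijection from $(0,n)$ to $(0,\infty)$.
Fix $\epsilon_0\in(0,n)$, and define $t_0$ by $h\sqrt{t_0}=a(\epsilon_0)$.
By Theorem \ref{thm_IMMSE} and Propositions \ref{prop_error} and \ref{prop_error2},
\[
I(t_0)\geq\int_{\epsilon_0}^n(n-\epsilon)\,d\log a(\epsilon)
=-(n-\epsilon_0)\log a(\epsilon_0)+\int_{\epsilon_0}^n\log a(\epsilon)\,d\epsilon.
\]
There is no boundary term at $\epsilon=n$, because $a(\epsilon)$ grows like $(n-\epsilon)^{-1/2}$.
Equivalently,
\[
I(t_0)+\frac n2\log t_0+n\log h\geq\epsilon_0\log a(\epsilon_0)+\int_{\epsilon_0}^n\log a(\epsilon)\,d\epsilon.
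\]
Letting $\epsilon_0\to0$ and using Lemma \ref{lem_info}, we obtain
\begin{equation}\label{FK}
h^n|\Sigma|\geq(2\pi e)^{\frac n2}\exp\int_0^n\log a(\epsilon)\,d\epsilon.
\end{equation}

For $n\geq3$,
\begin{align*}
\int_0^n\log a_n&=(n\log n-n)-\frac12\big((n+1)\log(n+1)-n\big)+\frac{n-1}2\\
&=n\log n-\frac{n+1}2\log(n+1)-\frac12.
\end{align*}
For $n=2$,
\begin{align*}
\int_0^2\log\tilde a_2&=7\log2+(2\log2-2)-(6\log2-2)-(\log2-1)\\
&\quad-(10\log20-9\log18-1)\\
&=2-\log5+9\log\tfrac9{10}.
\end{align*}
In both cases the right side of \eqref{FK} equals $n^n\kappa_n|B^n|$.
Testing the definition of $h$ with a constant function now gives
\[
|\pt\Sigma|+\int_\Sigma|H|\geq h|\Sigma|\geq n\big(\kappa_n|B^n|\big)^{\frac1n}|\Sigma|^{\frac{n-1}n}.
\]
This holds for every compact $n$-dimensional submanifold of $\R^N$, so Lemma \ref{lem_coarea} completes the proof.
\end{proof}

\begin{remark}\label{rmk_kappa}
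For $n\geq3$ and $z=\frac{n+1}2$ we have
\[
\kappa_n=\frac{\Gamma(z+\frac12)\,e^{z-1}}{\sqrt2\,z^z}.
\]
The logarithmic derivative in $z$ is $(\Gamma'/\Gamma)(z+\frac12)-\log z$, which is positive.
So $\kappa_n$ increases, and Stirling's formula gives the limit $\sqrt\pi/e$.
\end{remark}

\begin{remark}
Theorem \ref{thm_Euc} also holds for immersions.
A compact immersed submanifold is a smooth limit of embedded ones in a larger Euclidean space, and $\kappa_n$ does not depend on $m$.
\end{remark}

\subsection{Manifolds with nonnegative intermediate Ricci curvature}
In this subsection $\Ric_n\geq0$ and $k=n-1$.
We may assume $\theta>0$, since otherwise there is nothing to prove.
The first step is a Willmore-type inequality for varifolds.

\begin{proposition}\label{prop_Will}
Let $V$ be a nonzero integral $k$-varifold of finite mass in $M$.
Suppose that
\begin{equation}\label{bddH}
|\delta V(Y)|\leq k\lambda\int|Y|\,d\|V\|
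\end{equation}
for all smooth compactly supported vector fields $Y$.
Then $\lambda^k\|V\|(M)\geq\theta|S^k|$.
\end{proposition}

\begin{proof}
Let $A=\supp\|V\|$.
By the monotonicity formula, $V$ has density at least $1$ at every point of $A$.
Hence $\cH^k(E)\leq\|V\|(E)$ for Borel sets $E\subset A$.
By Theorem \ref{thm_Menne}, $A$ is the disjoint union of an $\cH^k$-null set $Z$ and Borel sets $A_j\subset L_j$ with the following property.
At each $x\in A_j$, the set $A\cap L_j$ has density $1$ in $L_j$, and the mean curvature $H$ of $L_j$ satisfies $|H(x)|\leq k\lambda$.

By Lemma \ref{lem_Lusin}, a.e.\@ $y\in M$ has a unique nearest point $x$ in $A$, this point lies in some $A_j$, and $y$ is not in its cut locus.
Fix such a $y\notin A$, and write $y=\exp_xv$ with $|v|=d_M(x,y)$.
The function $c(\cdot,y)|_{L_j}$ is $C^2$ near $x$, and on a set of density $1$ at $x$ it is at least its value at $x$.
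Therefore its gradient vanishes at $x$, that is, $v\perp T_xL_j$, and its Hessian $Q$ at $x$ is nonnegative.
By Lemma \ref{lem_comp},
\[
\tr Q=\tr_{T_xL_j}\Hess_xc(\cdot,y)-\langle H,v\rangle\leq k-\langle H,v\rangle.
\]

The normal exponential map $\Phi$ of $L_j$ is $C^1$, and its differential factors as in \cite{CMS01,KLR}.
To see this, let $(x(s),v(s))$ be a curve in the normal bundle through $(x,v)$, with $x'(0)=\xi$ and covariant derivative $v'(0)$.
The map $x'\mapsto\exp_{x'}(-\nabla c(\cdot,y)(x'))$ is constant, so
\[
\frac d{ds}\Big|_{s=0}\Phi(x(s),v(s))=D(\exp_x)_v\big(v'(0)+\Hess_xc(\cdot,y)\,\xi\big).
\]
The tangential part of the vector in parentheses is $Q\xi$.
When $\xi=0$, that vector is the normal vector $v'(0)$.
Hence, by Lemma \ref{lem_comp} and the arithmetic-geometric mean inequality,
\[
|\det D\Phi(x,v)|=|\det D(\exp_x)_v|\det Q\leq\big(1+\lambda\langle\omega_x,v\rangle_+\big)^k,
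\]
where $\omega_x$ is a unit normal vector with $H=-|H|\omega_x$.

Fix $o\in A$.
If $y\in B_r(o)$, then $|v|<r$, so the area formula gives
\[
|B_r(o)|\leq\cH^k(A)\int_{\{v\in\R^{N-k}:\,|v|<r\}}\big(1+\lambda(v_1)_+\big)^k\,dv.
\]
Divide by $r^N$ and let $r\to\infty$ to get
\[
\theta|B^N|\leq\lambda^k\|V\|(M)\int_{B^{N-k}}(v_1)_+^k\,dv.
\]
Polar coordinates in the first factor of $\R^{k+1}\times\R^{N-k-1}$ show that the last integral equals $|B^N|/|S^k|$.
\end{proof}

The second step produces fillings.
Let $\cR$ be the group of integer multiplicity rectifiable $n$-currents in $M$ with finite mass, not necessarily compactly supported.
It is complete for the metric $\M(R-R')$.
Put
\[
\Lambda_0=\frac1n\big(n\theta|B^n|\big)^{-\frac1k}.
\]

\begin{proposition}\label{prop_fill}
Let $\Lambda>\Lambda_0$, and let $T\in\cR$ satisfy $\M(\pt T)<\infty$.
Then there is $S\in\cR$ with $\pt S=\pt T$ and $\M(S)\leq\Lambda\,\M(\pt T)^{n/k}$.
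\end{proposition}

\begin{proof}
The function $F(R)=\Lambda\,\M(\pt R)^{n/k}$ is lower semicontinuous on $\cR$.
Let $R$ be given by Theorem \ref{thm_Eke}.
If $\pt R=0$, then $S=T-R$ has the required properties.

Suppose instead that $\pt R\neq0$.
This current has finite mass, so it is integer rectifiable and defines an integral $k$-varifold $V$.
Let $\phi_s$ be the flow of a smooth compactly supported vector field $Y$, and put $R_s=R+\phi_\sharp([0,s]\times\pt R)$.
Then
\[
\pt R_s=(\phi_s)_\sharp\pt R,\qquad\M(R_s-R)\leq s\int|Y|\,d\|V\|+o(s).
\]
Expanding $F(R)\leq F(R_s)+\M(R_s-R)$ to first order in $s$, for both $Y$ and $-Y$, gives
\[
\Lambda\,\frac nk\,\M(\pt R)^{\frac1k}\,|\delta V(Y)|\leq\int|Y|\,d\|V\|.
\]
This is \eqref{bddH} with $\lambda=(n\Lambda)^{-1}\M(\pt R)^{-1/k}$.
Proposition \ref{prop_Will} then gives $(n\Lambda)^{-k}\geq\theta|S^k|=n\theta|B^n|$, which contradicts $\Lambda>\Lambda_0$.
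\end{proof}

The last step shows that a least filling has compact support.

\begin{proof}[Proof of Theorem \ref{thm_fill}]
By the compactness theorem there is $S\in\cR$ of least mass among the elements of $\cR$ with boundary $\pt T$.
Proposition \ref{prop_fill} gives
\[
\M(S)\leq\Lambda_0\,\M(\pt T)^{n/k}.
\]
Let $S_r$ be the restriction of $S$ to $M\setminus B_r(o)$, and let $q(r)=\M(S_r)$.
For a.e.\@ large $r$, slicing gives $\M(\pt S_r)\leq-q'(r)$.
Moreover $S_r$ has least mass for its own boundary, since otherwise $S$ could be improved.
Proposition \ref{prop_fill} therefore gives $q\leq\Lambda_0(-q')^{n/k}$, that is,
\[
\big(q^{1/n}\big)'\leq-\frac1n\Lambda_0^{-k/n}\qquad\text{for a.e.\@ large $r$ with }q(r)>0.
\]
As $q$ is nonincreasing, it vanishes for large $r$.
Thus $S$ is compactly supported, and $\M(T)\leq\M(S)\leq\Lambda_0\M(\pt T)^{n/k}$.
This is the claimed inequality.
\end{proof}

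\begin{proof}[Proof of Corollary \ref{cor_sharp}]
Every compact domain $E\subset\Sigma$ with smooth boundary is itself area-minimizing.
Apply Theorem \ref{thm_fill} to each such $E$, and then Lemma \ref{lem_coarea}.
\end{proof}

\begin{remark}\label{rmk_sharp}
Let $M_0^n$ be a rotationally symmetric manifold of nonnegative sectional curvature that is conical outside a compact set and has asymptotic volume ratio $\theta$.
Then $M=M_0\times\R^m$ has the same ratio.
Let $\Sigma_r=B_r\times\{0\}$, where $B_r\subset M_0$ is the ball about the pole.
Projecting onto $M_0$ and using the constancy theorem shows that $\Sigma_r$ is area-minimizing.
As $r\to\infty$, we have $|\pt\Sigma_r|^n/|\Sigma_r|^{n-1}\to n^n\theta|B^n|$.
So the constants in Theorem \ref{thm_fill} and Corollary \ref{cor_sharp} cannot be improved.
\end{remark}

\appendix
\section{Nearest Points to Varifolds}

Here we show that null subsets of a varifold with bounded mean curvature do not contribute to the volume estimate in Proposition \ref{prop_Will}.
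This is a Riemannian counterpart of the Lusin property in \cite{San20}.
The test vector field below is the one used in the maximum principle for varifolds \cite{Whi10}.
No curvature assumption is needed.

\begin{lemma}\label{lem_Lusin}
Let $V$ be a nonzero integral $k$-varifold in $M$ satisfying \eqref{bddH}, and let $A=\supp\|V\|$.
Let $Z\subset A$ satisfy $\cH^k(Z)=0$.
Then a.e.\@ $y\in M$ has a unique nearest point $\pi(y)\in A$, the point $y$ is not in the cut locus of $\pi(y)$, and $\pi(y)\notin Z$.
\end{lemma}

\begin{proof}
The function $\varphi(y)=\min_{x\in A}c(x,y)$ is $c$-concave on every bounded open set.
By Theorem 3.10 and Propositions 3.14 and 4.1 of \cite{CMS01}, the following hold at every $y$ in a set $\Omega$ of full measure.
The function $\varphi$ has a second order Taylor expansion at $y$.
The nearest point $x=\pi(y)$ is unique and is not in the cut locus of $y$.
Finally, $\pi|_\Omega$ is differentiable at $y$, with
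\[
D\pi=D(\exp_y)_{-\nabla\varphi(y)}\circ W,\qquad W:=\Hess_yc(x,\cdot)-\Hess_y\varphi\geq0.
\]

We claim that $W$ has rank at least $k$.
Suppose not, and let $\Pi$ be the orthogonal projection of $T_yM$ onto $\ker W$.
Let $B:T_xM\to T_yM$ be the mixed second derivative of $c$ at $(x,y)$, which is invertible.
Fix $s>0$.
For $x'=\exp_x\xi$ near $x$, put $y'=\exp_y(-s\Pi B\xi)$.
Since $W\Pi=0$, we have $c(x,y')-\varphi(y')=o(|\xi|^2)$.
If $x'\in A$, Taylor expansion of $c$ therefore gives
\[
0\leq c(x',y')-\varphi(y')=c(x',y)-c(x,y)-s|\Pi B\xi|^2+o(|\xi|^2).
\]
It follows that the smooth function
\[
g(x')=c(x',y)-c(x,y)-s|\Pi B\xi|^2+|\xi|^2
\]
vanishes at $x$ and satisfies $g\geq\frac12|\xi|^2$ on $A$ near $x$.

The kernel of $\Pi B$ has dimension less than $k$, so every $k$-plane $P\subset T_xM$ contains a unit vector orthogonal to it.
Hence $\tr_P(B^*\Pi B)$ has a positive lower bound that is independent of $P$.
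Since $\nabla g(x)$ does not depend on $s$, we can choose $s$ so large that
\begin{equation}\label{neg}
\tr_P\Hess g+k\lambda|\nabla g|<0
\end{equation}
for all $k$-planes $P$ at $x$, and hence for all $k$-planes at points of a small ball $U$ about $x$.
Shrink $U$ so that $g\geq\frac12|\xi|^2$ on $A\cap U$.
Let $\eta\geq0$ be smooth and nonincreasing, with $\eta(0)>0$ and $\eta=0$ on $[\tau,\infty)$.
For small $\tau$, the field $\eta(g)\nabla g$ vanishes near $A\cap(U\setminus U')$, where $U'$ is the concentric ball of half the radius.
After a cut-off that does not change it near $A\cap U$, we may use it in \eqref{bddH}.
Since $\eta'\leq0$, this gives
\[
\int_{\{x'\in U\}}\eta(g)\big(\tr_P\Hess g+k\lambda|\nabla g|\big)\,dV(x',P)\geq0.
\]
This contradicts \eqref{neg}, because $x\in\supp\|V\|$.
The claim follows.

By \cite[3.1.8]{Fed69} and the claim, $\Omega$ is covered up to a null set by countably many measurable sets $E$ with the following properties.
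The map $\pi|_E$ is Lipschitz and takes values in one chart.
For one coordinate projection $p$ of that chart onto $\R^k$, the map $p\circ\pi$ has differential of rank $k$ on $E$.
The image under $p$ of the part of $Z$ in the chart is Lebesgue null in $\R^k$.
By the coarea formula, the positive $k$-dimensional Jacobian of $p\circ\pi$ has integral zero over the preimage of this null set in $E$.
Hence $E\cap\pi^{-1}(Z)$ has measure zero.
\end{proof}

\end{document}
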